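\documentclass{amsart}
\usepackage{amsmath,amssymb}

\newcommand{\mcO}{\mathcal{O}}
\newcommand{\mfp}{\mathfrak{p}}
\newcommand{\mfc}{\mathfrak{c}}
\newcommand{\mfa}{\mathfrak{a}}
\newcommand{\Wh}{\mathcal{W}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Gm}{\mathbb{G}_{\mathrm{m}}}
\newcommand{\sm}[1]{\left(\begin{smallmatrix}#1\end{smallmatrix}\right)}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Mat}{Mat}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Ker}{Ker}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\disc}{disc}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\Nm}{N}
\DeclareMathOperator*{\Av}{Av}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
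\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\title[Lifting from cyclic tori]{Explicit lifting from cyclic tori to $\GL_m$ by twisted geometric crystals}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $E/F$ be a cyclic extension of $p$-adic fields of degree $m$, and $\pi_\theta$ the lifting to $\GL_m(F)$ of a character $\theta$ of $E^\times$.
We express the $\gamma$-factor of $\pi_\theta$ against any generic representation of $\GL_n(F)$ as an integral over a Galois twist of a geometric crystal, for all $m$, $n$ and $p$.
The integrand involves a character of order $m$, which cannot be omitted.
We deduce a realization of $\pi_\theta$ by explicit operators.
This solves, for cyclic extensions, a problem of Kazhdan and of Braverman--Kazhdan.
\end{abstract}

\subjclass[2020]{Primary: 22E50; Secondary: 11F70, 11S37}

\maketitle

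\section{Introduction}
Let $F$ be a $p$-adic field and $E$ an \'etale $F$-algebra of degree $m$, so that $E^\times$ is a maximal torus of $\GL_m(F)$.
The local Langlands correspondence attaches to a unitary character $\theta$ of $E^\times$ an irreducible tempered representation $\pi_\theta$ of $\GL_m(F)$, called the \emph{lifting} of $\theta$.
If $E=F^m$, it is a principal series representation.
If $E$ is a field, it is the representation with $L$-parameter $\Ind_{W_E}^{W_F}\theta$.

The principal series is given by formulas which are uniform in $\theta$, and one would like to have such formulas for the other tori.
For $m=2$ they are provided by the Weil representation (see \cite[Section 1]{JL}), and for $m=3$ Kazhdan obtained them from the minimal representation of $D_4$ in \cite{Ka90}.
In \cite{Ka95} he proposed to construct these ``forms of the principal series'' for every $m$ by Galois twisting.

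Braverman and Kazhdan developed this idea in terms of $\gamma$-factors in \cite[Section 8]{BK}.
The representation $\pi_\theta$ is determined by the factors $\gamma(s,\pi_\theta\times\tau,\psi)$, where $\tau$ runs over the generic representations of the groups $\GL_n(F)$.
In the split case these factors are governed by the \emph{geometric crystal} $\mathbf{X}=\Gm^{m\times n}$ of \cite{BeK}.
For $x=(x_{ij})\in\mathbf{X}$ with rows $x_1,\ldots,x_m$, put
\[
f=\sum_{i,j}x_{ij},\qquad z_i=\prod_j x_{ij},\qquad b=b(x_1)\cdots b(x_m),\qquad \Omega=\bigwedge_{i,j}\frac{dx_{ij}}{x_{ij}},
\]
where $b(x_i)$ is the lower bidiagonal matrix with $x_i$ on the diagonal and $1$'s below it.
The group $\mathfrak{S}_m$ acts birationally on $\mathbf{X}$, permuting the $z_i$ and preserving $f$, $b$ and $\pm\Omega$.
Twisting by $E$, we obtain a $p$-adic manifold $X_E$ with a measure $|\Omega|$ and maps
\[
f\colon X_E\to F,\qquad z\colon X_E\to E^\times,\qquad b\colon X_E\to\GL_n(F).
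\]
The problem is to recover the $\gamma$-factors of $\pi_\theta$, and then $\pi_\theta$ itself, from these twisted data.

In this paper we solve this problem when $E/F$ is a cyclic field extension.
One more ingredient is needed.
A point of $X_E$ determines a periodic difference operator of order $m$.
From the monodromy of this operator we form an explicit determinant $\eta\colon X_E\to F^\times$ (Definition \ref{defn:XE}).
Let $\kappa$ be a character of $F^\times$ with kernel $\Nm_{E/F}(E^\times)$, let $\lambda=\lambda(E/F,\psi)$ be the Langlands constant, and put $\delta(b)=\prod_j|b_{jj}|^{n+1-2j}$.
Definition \ref{defn:XE} also gives an exhaustion of $X_E$ by explicit subsets $X_E(R)$.

\begin{thm}[Theorem \ref{thm:main}]\label{thm:intro}
Let $E/F$ be cyclic of degree $m$, and $\theta$ a unitary character of $E^\times$.
Let $\tau$ be an irreducible generic representation of $\GL_n(F)$, and $W$ a function in its $\psi^{-1}$-Whittaker model.
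If $R$ and $\mathrm{Re}(s)$ are large enough, then
\[
\lambda\int_{X_E(R)}\kappa(\eta)\,\theta(z)\,|\Nm_{E/F}z|^{s}\,\psi(f)\,\delta(b)^{-\frac12}\,W(b)\,|\Omega|
=\gamma(1-s,\pi_\theta^\vee\times\tau^\vee,\psi)\,W(1),
\]
and the integral converges absolutely.
\end{thm}

There is no condition on $m$, $n$ or $p$.
In particular, $E/F$ may be wildly ramified, and $\theta$ need not be regular.
By taking $n=m-1$, we obtain explicit operators which realize the lifting on a Hilbert space independent of $\theta$ (Theorem \ref{thm:forms}).
We also show that, for every $m\geq2$, Theorem \ref{thm:intro} becomes false if the factor $\kappa(\eta)$ is removed, whatever constant is used in place of $\lambda$ (Proposition \ref{prop:nec}).

Let us describe the proof.
The quotient of $\mathbf{X}$ by $\mathfrak{S}_m$ is birational to the space of $n\times m$ matrices $Y$.
Such a matrix has two natural completions to a square matrix, $A(Y)$ of size $m$ and $B(Y)$ of size $n$.
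The sum of $\kappa(\eta)\theta(z)$ over the points of $X_E$ above $Y$, multiplied by the Jacobian, turns out to be one side of the endoscopic character relation for automorphic induction, evaluated at $\pm A(Y)$.
Thus our integral pairs the $\kappa$-twisted character of $\pi_\theta$ at $\pm A(Y)$ with $W(B(Y))$.
We then average over conjugation by a compact open subgroup.
This replaces the twisted character by the matrix coefficient of a single Howe vector, and the resulting integral can be read off from the local functional equation.

We now comment on the relation to earlier work.
When $p\nmid m$, the supercuspidal $\pi_\theta$ can be described by compact induction (see \cite{BH} and its sequels), but the inducing data depend on the ramification of $\theta$.
As far as we know, no formula of the above uniform type had been proved for a field extension of degree $m\geq4$, apart from the classical case $n=1$.
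The character relation that we use is due to Kazhdan \cite{Ka84} and Henniart--Herb \cite{HH}.
The way we rewrite its transfer factor is in the spirit of Kottwitz \cite{Ko}.
The description of the $\mathfrak{S}_m$-action by refactorization is known (see \cite{Et,LP}).
The compact subgroups and vectors of Section \ref{sec:Howe} go back to Howe and Rodier \cite{Ro}, and their use for $\gamma$-factors to Baruch \cite{Ba}.
Proposition \ref{prop:RS} is parallel to the finite field formulas of \cite{SZ}, and Lemma \ref{lem:slice} is an integral variant of Steinberg's cross-section \cite{St}.

Our results have two limitations.
First, they cover cyclic fields and their products (Remark \ref{rem:product}), hence all unramified tori, but not non-cyclic fields.
Second, the conjectures of \cite{BK} are phrased in terms of conjugation-invariant distributions.
We compute the $\gamma$-factors on Whittaker models instead, and make no assertion about those distributions.

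The paper is arranged as follows.
In Section \ref{sec:crystal} we construct $X_E$ from difference operators.
In Section \ref{sec:Howe} we compute a Rankin--Selberg integral of Howe vectors.
In Section \ref{sec:char} we express $\gamma$-factors through twisted characters.
In Section \ref{sec:main} we prove the main theorem and the two complements stated after it.

\medbreak
\noindent{\bfseries Notation.}\quad
We write $\mcO$, $\mfp$ and $q$ for the valuation ring of $F$, its maximal ideal and the cardinality of $\mcO/\mfp$.
The normalized absolute value of $F$ is extended to $\overline{F}$.
We fix a nontrivial character $\psi$ of $F$ and give $F$ the self-dual measure.
Affine spaces and unipotent groups carry the product measures.
The symbol $\Av$ denotes the average over a compact group, or over a translate of a lattice in a vector space.

Put $G_r=\GL_r(F)$.
Let $e_1,\ldots,e_r$ be the standard row vectors, $U_r$ the upper unipotent subgroup, $P_r=\{g\in G_r\mid e_rg=e_r\}$, and $w_r$ the antidiagonal permutation matrix.
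We write $d^+g$ for the additive measure on matrices, and $dg=|\det g|^{-r}d^+g$.
We put $\psi(u)=\psi(\sum u_{i,i+1})$ for $u\in U_r$.
The discriminant of the characteristic polynomial of $g$ is $\disc g$, and $D(g)=(\det g)^{1-r}\disc g$.
For an irreducible generic representation $\sigma$, we denote its central character by $\omega_\sigma$ and its Whittaker model by $\Wh(\sigma,\psi)$.
Right translation is denoted by $\rho$.

Throughout, $m,n\geq1$ and $\varepsilon=(-1)^n$, the extension $E/F$ is cyclic of degree $m$, $\Nm=\Nm_{E/F}$, and $\theta$, $\kappa$, $\lambda$ are as above.
We write $\kappa(g)=\kappa(\det g)$.

\section{Geometric crystals and their twists}\label{sec:crystal}
\subsection{Periodic difference operators}
Let $S$ be the shift $(Sv)_j=v_{j-1}$ on sequences $(v_j)_{j\in\Z}$.
Let $\mathbf{L}$ be the affine space of operators
\[
L=S^m+a_1S^{m-1}+\cdots+a_m,
\]
where each $a_k=(a_k(j))_j$ is an $n$-periodic sequence, and put $dL=\bigwedge da_k(j)$.

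Let $C$ be the $n\times(n+m)$ matrix with $C_{jj}=1$, $C_{j,j+k}=a_k(j)$, and all other entries zero.
It expresses $(Lv)_1,\ldots,(Lv)_n$ in terms of $v_{1-m},\ldots,v_n$.
We write
\[
C=u\cdot(I_n\mid Y),
\]
where $u$ is upper unipotent and $Y=Y(L)$ has size $n\times m$.
Let $b(L)$ consist of the last $n$ columns of $C$.
It is lower triangular with diagonal entries $a_m(j)$.
We also put $f(L)=\sum_{j=1}^na_1(j)$.

For any $n\times m$ matrix $Y$, we define
\[
A(Y)=\text{the first $m$ rows of }\begin{pmatrix}-Y\\ I_m\end{pmatrix},\qquad
B(Y)=\text{the last $n$ columns of }(I_n\mid Y).
\]
For $Y=Y(L)$, the definitions give
\begin{equation}\label{eq:bf}
b(L)=uB(Y),\qquad f(L)=\sum_{j<n}u_{j,j+1}+Y_{n1}.
\end{equation}

\begin{lem}\label{lem:LY}
Let $Y=Y(L)$ and $b=b(L)$.
\begin{enumerate}
\item We have $\det(\varepsilon A(Y))=\det B(Y)=\det b$.
\item If $\det b\neq0$, then $A(Y)$ is the matrix of $S^n$ on $\Ker L$ in the coordinates $v_{n-m+1},\ldots,v_n$.
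\item On the locus $\det b\neq0$, the map $L\mapsto Y$ is an open immersion with Jacobian $\pm\prod_jb_{jj}^{\,j-1}$.
\end{enumerate}
\end{lem}

\begin{proof}
Put $Z=\sm{-Y\\ I_m}$, and let $Z^{(j)}$ consist of its rows $j+1,\ldots,j+m$.
Then $Z^{(n)}=I_m$ and $Z^{(0)}=A(Y)$.
The equality $CZ=0$ says that the $j$-th row of $Y$ is
\begin{equation}\label{eq:row}
\bigl(a_1(j),\ldots,a_m(j)\bigr)\,Z^{(j)}.
\end{equation}
Hence $\det Z^{(j-1)}=(-1)^ma_m(j)\det Z^{(j)}$, which gives (1).

If no $a_m(j)$ vanishes, any $m$ consecutive values are coordinates on $\Ker L$.
For $v\in\Ker L$, the matrix $Z$ expresses $v_{1-m},\ldots,v_n$ in terms of the last $m$ of them.
This gives (2).

Finally, \eqref{eq:row} can be solved uniquely for $L$ on the open set of those $Y$ for which all $Z^{(j)}$ are invertible.
As $Z^{(j)}$ depends only on the $a_k(l)$ with $l>j$, the Jacobian is $\pm\prod_{j=1}^n\det Z^{(j)}=\pm\prod_la_m(l)^{l-1}$.
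\end{proof}

\subsection{The twisted crystal}
We regard the rows of $x\in\mathbf{X}$ as $n$-periodic sequences, and put
\[
L_x=(S+x_1)\cdots(S+x_m).
\]
Then $f(L_x)=\sum x_{ij}$ and $b(L_x)=b(x_1)\cdots b(x_m)$, in agreement with the introduction.
Let $\mathbf{Z}$ be the variety of pairs $(L,z)\in\mathbf{L}\times\Gm^m$ such that the $z_i$ are distinct and are the eigenvalues of $\varepsilon A(Y(L))$.
It is an \'etale $\mathfrak{S}_m$-cover of an open subset of $\mathbf{L}$.

\begin{prop}\label{prop:birat}
The map $x\mapsto(L_x,z(x))$ is birational from $\mathbf{X}$ to $\mathbf{Z}$, and
\[
\Omega=\pm\frac{dL}{\prod_iz_i\prod_{i<k}(z_i-z_k)}.
\]
\end{prop}

\begin{proof}
On the line $\Ker(S+x_i)$, the operator $\varepsilon S^n$ acts by $z_i$.
The kernels of the right factors $(S+x_i)\cdots(S+x_m)$ form an $S^n$-stable flag in $\Ker L_x$ whose graded pieces are isomorphic to these lines.
So the map sends the locus where the $z_i$ are distinct into $\mathbf{Z}$.
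It is injective there, because the flag is determined by the ordering of the eigenvalues, and each right factor is determined by its kernel.

We check that $\mathbf{Z}$ is irreducible.
Consider the tuples $(z,v^{(1)},\ldots,v^{(m)})$ such that the $z_i$ are distinct and nonzero, $\varepsilon S^nv^{(i)}=z_iv^{(i)}$, and $\det(v^{(i)}_{j+k})_{1\leq i,k\leq m}\neq0$ for all $j$.
They form an open subset of an affine space.
There is a unique monic operator of order $m$ killing all the $v^{(i)}$, and it is $n$-periodic by uniqueness.
This defines a surjective morphism onto $\mathbf{Z}$.
Thus $\mathbf{X}$ and $\mathbf{Z}$ are irreducible of dimension $mn$, and birationality follows since the characteristic is zero.

For the formula, it suffices by induction on $m$ to show that the Jacobian of $(L',x_m)\mapsto L'(S+x_m)$ at $L'=(S+x_1)\cdots(S+x_{m-1})$ is $\pm\prod_{i<m}(z_i-z_m)$.
The differential is
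\[
(\dot L',\dot x)\mapsto \dot L'(S+x_m)+L'\dot x.
\]
Every periodic operator $T$ of order less than $m$ is uniquely $T'(S+x_m)+r$ with $r$ of order zero, and $T\mapsto(T',r)$ is a unipotent change of coordinates.
Here $r=(Tv)/v$, where $v$ spans $\Ker(S+x_m)$.
Hence the Jacobian is, up to sign, the determinant of $\dot x\mapsto L'(\dot xv)/v$.
This is the determinant of $L'$ on the $n$-dimensional space $\Ker(\varepsilon S^n-z_m)$.
On that space $S+x_i$ has determinant $z_i+(-1)^{n-1}\varepsilon z_m=z_i-z_m$.
\end{proof}

The group $\mathfrak{S}_m$ acts on $\mathbf{Z}$ by permuting the $z_i$, hence birationally on $\mathbf{X}$.
The $i$-th simple reflection exchanges the two factorizations of $(S+x_i)(S+x_{i+1})$.
Up to reversing the index $j$, this is the action of \cite[Theorem 8.9]{BK}; compare the formulas in \cite[Section 6]{Et}.
Since the action on $\mathbf{Z}$ is regular, its twist is easy to write down.

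For $g\in G_m$, let $\Delta(g)$ be the determinant of the matrix with rows
\[
e_m(-g)^{m-1},\ \ldots,\ e_m(-g),\ e_m.
\]
For $z\in E^\times$, we write $z\sim g$ if $z$ generates $E$ over $F$ and has the same characteristic polynomial as $g$.
In this case the polynomial is irreducible, so $\Delta(g)\neq0$.

\begin{defn}\label{defn:XE}
We put
\[
X_E=\bigl\{(L,z)\in\mathbf{L}(F)\times E^\times\bigm| z\sim\varepsilon A(Y(L))\bigr\}.
\]
On $X_E$ we have the maps $f=f(L)$, $b=b(L)$ and $\eta=\Delta(\varepsilon A(Y(L)))$, and the measure
\[
|\Omega|=|\Nm z|^{-1}|\disc z|^{-\frac12}\,|dL|.
\]
For $R\in q^{\Z}$, let $X_E(R)$ be the subset where $|Y(L)_{ij}|\leq R^{\,n+j-i}$ for all $i,j$.
\end{defn}

For a smooth function $W$ on $G_n$ with $W(ug)=\psi(u)^{-1}W(g)$ for $u\in U_n$, we put
\[
I_R(s,\theta,W)=\int_{X_E(R)}\kappa(\eta)\,\theta(z)\,|\Nm z|^{s}\,\psi(f)\,\delta(b)^{-\frac12}\,W(b)\,|\Omega|.
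\]

\subsection{Passage to matrices}
For a function $\Theta$ on $G_m$, we put
\[
J_R(s,\Theta,W)=\int_{|Y_{ij}|\leq R^{n+j-i}}\Theta\bigl(\varepsilon A(Y)\bigr)\,W\bigl(B(Y)\bigr)\,\psi(Y_{n1})\,|\det B(Y)|^{s-\frac{m+n}{2}}\,dY.
\]
Here and below, integrands are taken to be zero at singular matrices.

\begin{prop}\label{prop:IJ}
Put
\[
\Theta_\theta(g)=\kappa(\Delta(g))\,|D(g)|^{-\frac12}\sum_{z\sim g}\theta(z),
\]
which is understood to be zero if the sum is empty.
Then $I_R(s,\theta,W)=J_R(s,\Theta_\theta,W)$.
Both sides converge absolutely if $J_R(s,|D|^{-1/2},W)$ does.
\end{prop}

\begin{proof}
By \eqref{eq:bf}, we have $\psi(f)W(b)=\psi(Y_{n1})W(B(Y))$.
By Lemma \ref{lem:LY}, we have $\Nm z=\det B(Y)$ and $dY=\delta(b)^{-1/2}|\Nm z|^{(n-1)/2}|dL|$.
Therefore
\[
\delta(b)^{-\frac12}|\Omega|=|\Nm z|^{-\frac{m+n}{2}}\,|D(\varepsilon A(Y))|^{-\frac12}\,dY.
\]
It remains to sum over the fibers of $X_E\to\mathbf{L}(F)$.
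\end{proof}

\section{Howe vectors}\label{sec:Howe}
In this section we assume that the largest fractional ideal $\mfc$ on which $\psi$ is trivial lies in $\mfp$.
We put $V=\mathrm{vol}(\mcO)$, so that $\mathrm{vol}(\mfc)=V^{-1}$.

\subsection{Supports}
Let $H_r$ be the group of integral $r\times r$ matrices which are upper unipotent modulo $\mfc$, and $Q_r$ its subgroup of lower triangular matrices.
Then $H_r=U_r(\mcO)Q_r$, and $\chi(h)=\psi(\sum h_{i,i+1})$ is a character of $H_r$ which is trivial on $Q_r$.

\begin{lem}\label{lem:suppW}
Let $W$ be a function on $G_r$ such that $W(ugh)=\psi(u)W(g)\chi(h)$ for $u\in U_r$ and $h\in H_r$.
Then $W|_{P_r}$ is supported on $U_r(Q_r\cap P_r)$.
\end{lem}

\begin{proof}
We may assume $r\geq2$.
Suppose that $W(\diag(g,1))\neq0$.
Translating on the right by $\sm{I_{r-1}&y\\0&1}$ with $y$ integral, we get $\psi(e_{r-1}gy)=\psi(e_{r-1}y)$.
Thus $e_{r-1}g\equiv e_{r-1}$ modulo $\mfc$, that is, $g\in P_{r-1}Q_{r-1}$.
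We conclude by induction, applied to $g\mapsto W(\diag(g,1))$.
\end{proof}

Let $\sigma$ be an irreducible generic representation of $G_r$.
A function in $\Wh(\sigma,\psi)$ is determined by its restriction to $P_r$ (see \cite{BZ}).
So a function in $\Wh(\sigma,\psi)$ as in Lemma \ref{lem:suppW} is determined by its value at $1$.
If there is one with value $1$, we call it the \emph{Howe vector} of $\sigma$ for $\psi$, and denote it by $W_\sigma$.

Consider the projector $\mathbf{e}=\Av_{h\in H_r}\chi(h)^{-1}\rho(h)$.
If $W\in\Wh(\sigma,\psi)$ is fixed by $Q_r$, then
\begin{equation}\label{eq:average}
\mathbf{e}W=\Av_{u\in U_r(\mcO)}\psi(u)^{-1}\rho(u)W
\end{equation}
takes the value $W(1)$ at $1$.
Hence $\mathbf{e}W=0$ if $W(1)=0$.
Otherwise the Howe vector exists and $\mathbf{e}W=W(1)W_\sigma$.

When $W_\sigma$ exists, we define the matrix coefficient $M_\sigma$ by $\mathbf{e}\rho(g)W_\sigma=M_\sigma(g)W_\sigma$.
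It transforms by $\chi$ under $H_r$ on both sides, and
\begin{equation}\label{eq:M}
M_\sigma(g)=\Av_{y\in Q_r}W_\sigma(yg).
\end{equation}
We write $\|\cdot\|$ for the largest absolute value of the entries of a matrix.

\begin{lem}\label{lem:suppM}
\begin{enumerate}
\item If $M_\sigma(g)\neq0$, then $\|g\|=\|e_rg\|$.
\item For every $g\in G_r$, we have
\[
\int_{U_r}M_\sigma(ug)\psi(u)^{-1}\,du=V^{r(r-1)/2}\,W_\sigma(g).
\]
\end{enumerate}
\end{lem}

\begin{proof}
We have $H_r=1+\Lambda$ for a lattice $\Lambda$, and $\chi(1+X)=\psi(\tr(NX))$, where $N$ has $1$'s on the subdiagonal and zeros elsewhere.
The annihilator $\Lambda^\perp$ for the pairing $\psi(\tr(XX'))$ consists of the integral matrices which are upper triangular modulo $\mfc$.

If $M_\sigma(g)\neq0$, then $\chi(h)=\chi(ghg^{-1})$ on $H_r\cap g^{-1}H_rg$.
This means that
\[
N-g^{-1}Ng\in(\Lambda\cap g^{-1}\Lambda g)^\perp=\Lambda^\perp+g^{-1}\Lambda^\perp g.
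\]
Hence $g\xi=\xi'g$ for some $\xi,\xi'\in N+\Lambda^\perp$.
Reduction modulo $\mfp$ shows that the vectors $e_r\xi'^{\,i}$ with $0\leq i<r$ form a basis of $\mcO^r$.
Since $e_r\xi'^{\,i}g=e_rg\xi^i$, we get (1).

By (1), the integrand in (2) has compact support.
The translates of $W_\sigma$ span $\sigma$, so
\[
W\mapsto\int_{U_r}(\mathbf{e}\rho(u)W)(1)\,\psi(u)^{-1}\,du
\]
is a well-defined Whittaker functional on $\Wh(\sigma,\psi)$.
By uniqueness, (2) holds up to a constant.
At $g=1$, the integrand is the characteristic function of $U_r(\mcO)$, which determines the constant.
\end{proof}

\subsection{Rankin--Selberg integrals}
Let $\sigma$ and $\sigma'$ be irreducible generic representations of $G_k$ and $G_r$, where $k\geq r$.
Let $W\in\Wh(\sigma,\psi)$ and $W'\in\Wh(\sigma',\psi^{-1})$.
Put $\widetilde{W}(g)=W(w_k{}^tg^{-1})$, and define $\widetilde W'$ likewise.
If $k>r$, we put
\begin{align*}
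\Psi&=\int_{U_r\backslash G_r}W\begin{pmatrix}g&\\&I_{k-r}\end{pmatrix}W'(g)\,|\det g|^{s-\frac{k-r}{2}}\,dg,\\
\widetilde\Psi&=\int_{U_r\backslash G_r}\int
\widetilde{W}\left(\sm{g&&\\x&I_{k-r-1}&\\&&1}\sm{I_r&\\&w_{k-r}}\right)\widetilde{W}'(g)\,|\det g|^{1-s-\frac{k-r}{2}}\,dx\,dg,
\end{align*}
where $x$ runs over the matrices of size $(k-r-1)\times r$.
If $k=r$, we take $\Phi\in C_c^\infty(F^r)$, with Fourier transform $\widehat\Phi(y)=\int\Phi(x)\psi(x\,{}^ty)\,dx$, and put
\begin{align*}
\Psi&=\int_{U_r\backslash G_r}W(g)W'(g)\Phi(e_rg)\,|\det g|^s\,dg,\\
\widetilde\Psi&=\int_{U_r\backslash G_r}\widetilde W(g)\widetilde W'(g)\widehat\Phi(e_rg)\,|\det g|^{1-s}\,dg.
\end{align*}

\begin{thm}[{\cite[Theorem 2.7]{JPSS}}]\label{thm:JPSS}
The integrals $\Psi$ and $\widetilde\Psi$ converge absolutely in a right and a left half-plane, respectively.
They are rational in $q^{-s}$, and
\[
\widetilde\Psi=\omega_{\sigma'}(-1)^{k-1}\gamma(s,\sigma\times\sigma',\psi)\,\Psi.
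\]
\end{thm}

The $\gamma$-factor is symmetric in $\sigma$ and $\sigma'$.
With $\psi_t(x)=\psi(tx)$, it satisfies
\begin{equation}\label{eq:gamma}
\begin{gathered}
\gamma(s,\sigma\times\sigma',\psi_t)=\omega_\sigma(t)^r\omega_{\sigma'}(t)^k|t|^{kr(s-\frac12)}\gamma(s,\sigma\times\sigma',\psi),\\
\gamma(1-s,\sigma^\vee\times\sigma'^\vee,\psi)=\gamma(s,\sigma\times\sigma',\psi^{-1})^{-1}.
\end{gathered}
\end{equation}
We also recall that Whittaker functions have moderate growth.
In particular, on integral matrices they are $O(|\det g|^{-c})$, with $c$ depending only on the representation.

For $k>r$ and an $r\times r$ matrix $g$, we write $w(g)=\sm{0&g\\I_{k-r}&0}$.

\begin{prop}\label{prop:RS}
Assume that $\sigma$ has a Howe vector for $\psi$, and that $\sigma'$ has one for $\psi^{-1}$.
For $g\in G_r$, put
\[
W^\flat(g)=\begin{cases}W_\sigma(w(g))&(k>r),\\ W_\sigma(g)\psi(-g_{r1})&(k=r).\end{cases}
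\]
Then, for $\mathrm{Re}(s)$ large,
\[
V^{r(k-r)}\int_{\Mat_r(\mcO)}W^\flat(g)M_{\sigma'}(g)\,|\det g|^{s-\frac{k+r}{2}}\,d^+g
=\frac{\omega_{\sigma'}(-1)^{k-1}}{\gamma(s,\sigma\times\sigma',\psi)}.
\]
\end{prop}

\begin{proof}
By Lemma \ref{lem:suppM} (1), the condition $g\in\Mat_r(\mcO)$ may be replaced by $e_rg\in\mcO^r$.
Integrating first over $U_r$ and using Lemma \ref{lem:suppM} (2), we find that the left-hand side is
\begin{equation}\label{eq:unfold}
V^{r(k-r)+r(r-1)/2}\int_{U_r\backslash G_r}W^\flat(g)W_{\sigma'}(g)\mathbf{1}_{\mcO^r}(e_rg)\,|\det g|^{s-\frac{k-r}{2}}\,dg.
\end{equation}
We will show that this integral is of the form $\Psi$, with $\widetilde\Psi=V^{-r(k-r)-r(r-1)/2}$.
Theorem \ref{thm:JPSS} then gives the assertion.

Put $W_\sigma^*(g)=W_\sigma(w_k{}^tg^{-1}w_k)$, and define $W_{\sigma'}^*$ likewise.
These functions satisfy the hypothesis of Lemma \ref{lem:suppW} for $\psi^{-1}$ and $\psi$, respectively.
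Note that $U_r\backslash U_rQ_r$ has volume $\mathrm{vol}(H_r)/\mathrm{vol}(U_r(\mcO))=V^{-r(r+1)/2}$.

Suppose that $k>r$.
For any $r\times(k-r)$ matrix $y$ with entries in $\mfc$, we have
\[
w(g)\begin{pmatrix}I_{k-r}&0\\y&I_r\end{pmatrix}=\begin{pmatrix}I_r&gy\\0&I_{k-r}\end{pmatrix}w(g).
\]
So $W^\flat(g)\neq0$ implies $\psi((gy)_{r1})=1$ for all such $y$, that is, $e_rg\in\mcO^r$.
Hence the integral in \eqref{eq:unfold} is $\Psi$ for $W=\rho(w(I_r))W_\sigma$ and $W'=W_{\sigma'}$.
We have $\diag(I_r,w_{k-r})\,w(I_r)=\diag(w_r,I_{k-r})\,w_k$.
After the substitution $(g,x)\mapsto(gw_r,xw_r)$, we therefore get
\[
\widetilde\Psi=\int_{U_r\backslash G_r}\int W_\sigma^*\sm{g&&\\x&I_{k-r-1}&\\&&1}W^*_{\sigma'}(g)\,|\det g|^{1-s-\frac{k-r}{2}}\,dx\,dg.
\]
By Lemma \ref{lem:suppW}, the integrand is $1$ if $g\in U_rQ_r$ and $x$ has entries in $\mfc$, and it is $0$ otherwise.
Thus $\widetilde\Psi=V^{-r(r+1)/2-r(k-r-1)}$, as required.

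Suppose that $k=r$.
The integral in \eqref{eq:unfold} is $\Psi$ for $W_\sigma$, $W_{\sigma'}$ and $\Phi(x)=\psi(-x_1)\mathbf{1}_{\mcO^r}(x)$.
We have $\widehat\Phi=V^r\mathbf{1}_{e_1+\mfc^r}$.
After the substitution $g\mapsto gw_r$, Lemma \ref{lem:suppW} gives
\[
\widetilde\Psi=V^r\int_{U_r\backslash P_rQ_r}W_\sigma^*(g)W_{\sigma'}^*(g)\,|\det g|^{1-s}\,dg=V^{r-r(r+1)/2}.
\]
This is again the required value.
\end{proof}

\section{Twisted characters and $\gamma$-factors}\label{sec:char}
\subsection{Endoscopic character relation}
Put $\pi=\pi_\theta$.
It is tempered, hence generic, and it is isomorphic to its twist by $\kappa$.
We realize it on $\Wh(\pi,\psi)$ and put
\[
(\mathcal{I}W)(g)=\kappa(g)W(g).
\]
By the uniqueness of the Whittaker model, $\mathcal{I}$ preserves this space.
It is the unique operator which satisfies $\mathcal{I}\pi(g)=\kappa(g)^{-1}\pi(g)\mathcal{I}$ and fixes the Whittaker functional.

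By \cite{Le}, the distribution $\varphi\mapsto\tr(\pi(\varphi)\mathcal{I})$ is given by a locally integrable function $\Theta$ on $G_m$, the \emph{$\kappa$-twisted character} of $\pi$.
We take $\Theta$ to be locally constant on the regular semisimple set and zero elsewhere.
It satisfies
\begin{equation}\label{eq:equiv}
\Theta(xgx^{-1})=\kappa(x)^{-1}\Theta(g).
\end{equation}

Fix an embedding of $E$ into $\Mat_m(F)$, a generator $\varsigma$ of $\mathrm{Gal}(E/F)$, and $\xi\in E^\times$ with $\varsigma\xi=(-1)^{m-1}\xi$.
For regular $z\in E^\times$, put
\[
\Delta_0(z)=\xi\prod_{0\leq i<j<m}(\varsigma^iz-\varsigma^jz)\in F^\times.
\]

\begin{thm}[\cite{Ka84,HH}]\label{thm:HH}
The function $\Theta$ vanishes at elements which are not conjugate into $E^\times$.
There is a constant $c_0\neq0$ such that, for all regular $z\in E^\times$,
\[
\Theta(z)=c_0\,\kappa(\Delta_0(z))\,|D(z)|^{-\frac12}\sum_{i=0}^{m-1}\theta(\varsigma^iz).
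\]
\end{thm}

That the automorphic induction of \cite{HH} has $L$-parameter $\Ind_{W_E}^{W_F}\theta$ is shown in \cite{He}.
Note that $\Delta_0(z)^2$ is a constant multiple of a norm from $E$.
So the statement does not depend on whether $\kappa$ or $\kappa^{-1}$ is used in the transfer factor.

\begin{cor}\label{cor:HH}
We have $\Theta=c\,\Theta_\theta$ for a constant $c\neq0$.
\end{cor}

\begin{proof}
The map $z\mapsto e_mz$ identifies $E$ with $F^m$.
Thus $\Delta(z)$ is, up to a fixed sign, the determinant of $1,z,\ldots,z^{m-1}$ in a fixed basis of $E$.
By the Vandermonde formula, $\Delta(z)/\Delta_0(z)$ is constant.
This proves the assertion on $E^\times$.

Any $x\in G_m$ can be written as $x=x'y$ with $x'\in P_m$ and $y\in E^\times$.
Then $\Delta(xzx^{-1})=\Delta(z)/\det x'$, and $\kappa(x')=\kappa(x)$ because $\det y$ is a norm.
Hence $\Theta_\theta$ also satisfies \eqref{eq:equiv}.
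\end{proof}

The rest of this section is devoted to the following proposition.

\begin{prop}\label{prop:J}
For every compact open subgroup $K$ of $G_n$, there is an $R_0$ with the following property.
Let $\tau$ be an irreducible generic representation of $G_n$, let $W\in\Wh(\tau,\psi^{-1})$ be fixed by $K$, and let $R\geq R_0$.
Then, for $\mathrm{Re}(s)$ larger than a bound depending only on $\tau$, the integral $J_R(s,|D|^{-1/2},W)$ converges absolutely and
\[
J_R(s,\Theta,W)=\gamma(s,\pi\times\tau,\psi^{-1})^{-1}\,W(1).
\]
\end{prop}

\subsection{Reduction to $R=1$}\label{subsec:scale}
Take $t\in F^\times$ with $|t|=R$, and put $d_r=\diag(t^{-1},\ldots,t^{-r})$.
If $Y_{ij}=t^{n+j-i}Y'_{ij}$, then
\[
A(Y)=t^n\,d_mA(Y')d_m^{-1},\qquad B(Y)=t^m\,d_nB(Y')d_n^{-1},\qquad Y_{n1}=tY'_{n1}.
\]
The Jacobian of this substitution has absolute value $|t|^{mn(m+n)/2}$, and the self-dual measure for $\psi_t$ is $|t|^{1/2}$ times that for $\psi$.
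Put $\Theta_t(g)=\Theta(d_mgd_m^{-1})$ and $W_t(g)=W(d_ngd_n^{-1})$.
We obtain
\begin{equation}\label{eq:scale}
J_R(s,\Theta,W)=\omega_\pi(t)^n\omega_\tau(t)^m|t|^{mn(s-\frac12)}\,J_1(s,\Theta_t,W_t),
\end{equation}
where the last integral is formed with $\psi_t$ and its self-dual measure.

We have $W_t\in\Wh(\tau,\psi_t^{-1})$ and $W_t(1)=W(1)$.
The function $\Theta_t$ is the twisted character defined by $\pi(d_m)^{-1}\mathcal{I}\pi(d_m)$.
This operator fixes evaluation at $d_m$, which is a $\psi_t$-Whittaker functional.
By \eqref{eq:gamma}, it is therefore enough to prove the proposition for $\psi_t$, $W_t$ and $R=1$.

As $R$ grows, the ideal $\mfc$ attached to $\psi_t$ shrinks to zero, and $d_rQ_rd_r^{-1}\subseteq Q_r$.
We apply this to $W$ and to one fixed function in $\Wh(\pi,\psi)$ which is nonzero at $1$.
For $R\geq R_0$, with $R_0$ independent of $\tau$, we are thus reduced to the following situation:
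\begin{itemize}
\item $R=1$, $\mfc\subseteq\mfp$, and $\kappa$ is trivial on $1+\mfc$;
\item $\pi$ has a Howe vector for $\psi$;
\item $W$ is fixed by $Q_n$.
\end{itemize}
We assume this until the end of the section, and put
\[
s'=s-\frac{m+n}{2},\qquad W^0=\Av_{u\in U_n(\mcO)}\psi(u)\rho(u)W.
\]
By \eqref{eq:average}, either $W^0=0$ and $W(1)=0$, or $W^0=W(1)W_\tau$.

\begin{lem}\label{lem:trace}
The function $\Theta$ is invariant under conjugation by $H_m$.
If a function $\varphi$ on $G_m\cap\Mat_m(\mcO)$ satisfies $\varphi(gh)=\chi(h)^{-1}\varphi(g)$ for $h\in H_m$, then
\[
\int_{\Mat_m(\mcO)}\varphi(g)\Theta(g)\,d^+g=\int_{\Mat_m(\mcO)}\varphi(g)M_\pi(g)\,d^+g,
\]
provided that both sides converge absolutely.
\end{lem}

\begin{proof}
The first assertion holds since $\kappa$ is trivial on $H_m$.
For the second, we may assume that $\val(\det g)$ is constant on the support of $\varphi$.
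Then $\varphi\in C_c^\infty(G_m)$ and $\pi(\varphi)=\pi(\varphi)\mathbf{e}$.
The operator $\mathcal{I}$ commutes with $\mathbf{e}$, and it fixes $W_\pi$ by the uniqueness of the Howe vector.
Since $\mathbf{e}$ has rank one, we get
\[
\tr(\pi(\varphi)\mathcal{I})=\tr(\mathbf{e}\pi(\varphi)\mathbf{e})=\int\varphi(g)M_\pi(g)\,dg.\qedhere
\]
\end{proof}

For convergence we will use Harish-Chandra's theorem that $|\disc g|^{-1/2}$ is integrable on $\Mat_m(\mcO)$ (see \cite{HC}).
This function dominates $|D(g)|^{-1/2}$ there, and $\Theta=O(|D|^{-1/2})$ by Corollary \ref{cor:HH}.

\subsection{The case of $n\geq m$}\label{subsec:large}
Write $Y=\sm{g\\Y'}$ with $g$ of size $m\times m$, so that $A(Y)=-g$.
Absolute convergence follows from the preceding remark and the moderate growth of $W$.

Assume first that $n>m$.
Then $B(Y)=w(g)\,u(Y')$ and $\psi(Y_{n1})=\psi(u(Y'))$, where $u(Y')=\sm{I_{n-m}&Y'\\0&I_m}$.
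Let $u_1\in U_{n-m}(\mcO)$ and $u_2\in U_m(\mcO)$.
The substitution $g\mapsto u_2^{-1}gu_2$ does not change $\Theta(g)$, and
\[
w(u_2^{-1}gu_2)=\diag(u_2,u_1)^{-1}\,w(g)\,\diag(u_1,u_2).
\]
So it replaces $W(B(Y))\psi(Y_{n1})$ by $W(w(g)u)\psi(u)$, where $u=\diag(u_1,u_2)u(Y')$.
As $u_1$, $u_2$ and $Y'$ vary, $u$ runs uniformly over $U_n(\mcO)$.
Hence
\begin{equation}\label{eq:large}
J_1(s,\Theta,W)=\omega_\pi(-1)^{n+1}V^{m(n-m)}\int_{\Mat_m(\mcO)}\Theta(g)\,\varphi(g)\,|\det g|^{s'}\,d^+g
\end{equation}
with $\varphi(g)=W^0(w(g))$.
If $n=m$, then $B(Y)=g$, and the same substitution gives \eqref{eq:large} with $\varphi(g)=W^0(g)\psi(g_{m1})$.

We may now assume $W^0=W(1)W_\tau$.
In both cases $\varphi(gh)=\chi(h)^{-1}\varphi(g)$ for integral $g$ and $h\in H_m$.
For $n=m$ this uses the congruence $(gh)_{m1}\equiv g_{m1}$ modulo $\mfc$.
By Lemma \ref{lem:trace}, we may replace $\Theta$ by $M_\pi$ in \eqref{eq:large}.
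Proposition \ref{prop:RS}, applied to $(\tau,\pi,\psi^{-1})$, then gives
\[
J_1(s,\Theta,W)=\omega_\pi(-1)^{n+1}\,\frac{\omega_\pi(-1)^{n-1}}{\gamma(s,\tau\times\pi,\psi^{-1})}\,W(1).
\]
This proves Proposition \ref{prop:J} for $n\geq m$.

\subsection{The case of $n<m$}
Here the matrices $A(Y)$ fill only a proper affine subspace of $\Mat_m(F)$, which we have to thicken before we can use Lemma \ref{lem:trace}.

Put $l=m-n$, and let $\mfa$ be either $0$ or $\mfc$.
Let $H_l(\mfa)$ be the group of integral $l\times l$ matrices which are upper unipotent modulo $\mfa$.
With $*$ denoting arbitrary integral blocks and $h$ running over $H_l(\mfa)$, we define subsets of $\Mat_m(\mcO)$ by
\[
\mathcal{A}(\mfa)=\left\{\begin{pmatrix}*&*\\h&*\end{pmatrix}\right\},\qquad
\Sigma=\left\{\begin{pmatrix}*&*\\I_l&0\end{pmatrix}\right\},\qquad
\Sigma'=\left\{\begin{pmatrix}0&*\\I_l&*\end{pmatrix}\right\},
\]
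and subgroups of $H_m$ by
\[
\mathcal{K}(\mfa)=\left\{\begin{pmatrix}h&*\\0&I_n\end{pmatrix}\right\},\qquad
\mathcal{K}'(\mfa)=\left\{\begin{pmatrix}I_n&*\\0&h\end{pmatrix}\right\}.
\]

\begin{lem}\label{lem:slice}
The map $(x,g)\mapsto x^{-1}gx$ gives bijections
\[
\mathcal{K}(\mfa)\times\Sigma\to\mathcal{A}(\mfa),\qquad \mathcal{K}'(\mfa)\times\Sigma'\to\mathcal{A}(\mfa),
\]
which preserve the additive measures of total mass one.
\end{lem}

\begin{proof}
The anti-automorphism $g\mapsto w_m{}^tgw_m$ reduces the second assertion to the first.
The set $\mathcal{A}(\mfa)$ is stable under multiplication on either side by integral matrices which are upper unipotent modulo $\mfa$, so the map is well defined.

Let $a\in\mathcal{A}(\mfa)$, and let $x$ have rows $x_1,\ldots,x_m$, with $x_i=e_i$ for $i>l$.
For $x\in\mathcal{K}(\mfa)$, the condition $xax^{-1}\in\Sigma$ reads
\[
x_i=x_{n+i}\,a\qquad(1\leq i\leq l).
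\]
These equations determine $x_l,\ldots,x_1$ successively, as polynomials in $a$ with integer coefficients.
For $1\leq i\leq l$, the vector $e_{n+i}a$ is congruent modulo $\mfa$ to $e_i$ plus a combination of the $e_j$ with $j>i$.
By descending induction the same holds for $x_i$.
Thus the solution lies in $\mathcal{K}(\mfa)$, and the map is bijective.

The map and its inverse are given by integral polynomials in the matrix entries and the unit $(\det x)^{-1}$.
Hence they are isometries for $\|\cdot\|$.
In the source, as well as in the target, all balls of a given radius have the same measure.
Therefore the normalized measures correspond.
\end{proof}

In particular, a Borel function on $\mathcal{A}(\mfa)$ which is invariant under conjugation by $\mathcal{K}(\mfa)$ (resp.\ $\mathcal{K}'(\mfa)$) has the same average on $\mathcal{A}(\mfa)$ as on $\Sigma$ (resp.\ $\Sigma'$).
Since $\mathcal{A}(\mfc)$ is open, it follows that $|\disc|^{-1/2}$ is integrable on $\Sigma$, on $\Sigma'$ and on $\mathcal{A}(0)$.
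This gives the absolute convergence, for $\mathrm{Re}(s)$ large, of $J_1(s,|D|^{-1/2},W)$ and of all the integrals below.

Every $a\in\mathcal{A}(\mfc)$ has a unique expression
\[
a=u_1\begin{pmatrix}0&g\\h&0\end{pmatrix}u_2,\qquad
u_1=\begin{pmatrix}I_n&*\\0&I_l\end{pmatrix},\quad u_2=\begin{pmatrix}I_l&*\\0&I_n\end{pmatrix},
\]
with $g\in\Mat_n(\mcO)$ and $h\in H_l$.
We put
\[
\varphi_W(a)=\bigl(\chi(u_1)\chi(h)\chi(u_2)\bigr)^{-1}\,W(g)\,|\det g|^{s'}.
\]

\begin{lem}\label{lem:phi}
\begin{enumerate}
\item If $x=\sm{u&*\\0&h'}$ with $u\in U_n(\mcO)$ and $h'\in H_l$, then $\varphi_W(xa)=\chi(x)^{-1}\varphi_W(a)$.
\item If $y\in U_m(\mcO)$ has lower right $n\times n$ block $u$, then $\varphi_W(y^{-1}ay)=\varphi_{\psi(u)\rho(u)W}(a)$.
\item If $y\in H_m$, then $\varphi_{W^0}(ay)=\chi(y)^{-1}\varphi_{W^0}(a)$.
\end{enumerate}
\end{lem}

\begin{proof}
For (1), write $xu_1=u_1'\diag(u,h')$, with $u_1'$ of the same shape as $u_1$.
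Then $g$ and $h$ are replaced by $ug$ and $h'h$, and $W(ug)=\chi(u)^{-1}W(g)$.

For $y\in H_m$, write $u_2y=\sm{y_1&0\\y_3&y_2}u_2'$, with $u_2'$ of the same shape as $u_2$.
Here $y_1\in H_l$, $y_2\in H_n$, and $y_3$ has entries in $\mfc$.
We have
\[
\begin{pmatrix}0&g\\h&0\end{pmatrix}\begin{pmatrix}y_1&0\\y_3&y_2\end{pmatrix}
=\begin{pmatrix}I_n&gy_3(hy_1)^{-1}\\0&I_l\end{pmatrix}\begin{pmatrix}0&gy_2\\hy_1&0\end{pmatrix},
\]
and $\chi$ is trivial on the first factor on the right.
Therefore
\[
\varphi_W(ay)=\chi(y)^{-1}\varphi_{\chi(y_2)\rho(y_2)W}(a).
\]
This gives (3).
If $y\in U_m(\mcO)$, then $y_2=u$, and (2) follows with the help of (1).
\end{proof}

Now write $Y=(Y'\mid g)$, so that $g=B(Y)$ and $A(-Y)=\sm{I_n&Y'\\0&I_l}w(g)$.
The substitution $Y\mapsto-Y$ gives
\[
J_1(s,\Theta,W)=\omega_\pi(-1)^n\omega_\tau(-1)\,V^{mn}\Av_{\Sigma}(\Theta\varphi_W).
\]
By Lemma \ref{lem:phi} (2), the function $\Theta\varphi_W$ is invariant under conjugation by $\mathcal{K}(0)$.
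By the same lemma, its average under conjugation by $\diag(I_l,U_n(\mcO))$, which preserves $\mathcal{A}(0)$, is $\Theta\varphi_{W^0}$.
By Lemma \ref{lem:phi} (1) and (3), both $\Theta\varphi_{W^0}$ and $M_\pi\varphi_{W^0}$ are invariant under conjugation by $\mathcal{K}'(\mfc)$.
Hence Lemmas \ref{lem:slice} and \ref{lem:trace} give
\begin{align*}
\Av_{\Sigma}(\Theta\varphi_W)
&=\Av_{\mathcal{A}(0)}(\Theta\varphi_W)
=\Av_{\mathcal{A}(0)}(\Theta\varphi_{W^0})
=\Av_{\Sigma'}(\Theta\varphi_{W^0})\\
&=\Av_{\mathcal{A}(\mfc)}(\Theta\varphi_{W^0})
=\Av_{\mathcal{A}(\mfc)}(M_\pi\varphi_{W^0})
=\Av_{\Sigma'}(M_\pi\varphi_{W^0}).
\end{align*}
The elements of $\Sigma'$ are the products $w(g)u_2$, and $M_\pi\varphi_{W^0}$ does not depend on $u_2$.
Thus
\begin{equation}\label{eq:small}
J_1(s,\Theta,W)=\omega_\pi(-1)^n\omega_\tau(-1)\,V^{nl}\int_{\Mat_n(\mcO)}M_\pi(w(g))\,W^0(g)\,|\det g|^{s'}\,d^+g.
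\end{equation}

We may again assume $W^0=W(1)W_\tau$.
For $\sm{y_1&0\\y_3&y_2}\in Q_m$ with $y_1\in Q_n$, we have
\[
\begin{pmatrix}y_1&0\\y_3&y_2\end{pmatrix}w(g)=w(y_1g)\begin{pmatrix}y_2&y_3g\\0&I_n\end{pmatrix}.
\]
If $g$ is integral, the last factor lies in the kernel of $\chi$.
So \eqref{eq:M} gives $M_\pi(w(g))=\Av_{y_1\in Q_n}W_\pi(w(y_1g))$.
After the substitution $g\mapsto y_1^{-1}g$, we may therefore replace $M_\pi(w(g))W^0(g)$ in \eqref{eq:small} by $W(1)W_\pi(w(g))M_\tau(g)$.
Proposition \ref{prop:RS}, applied to $(\pi,\tau,\psi)$, and \eqref{eq:gamma} now give
\[
J_1(s,\Theta,W)=\frac{\omega_\pi(-1)^n\omega_\tau(-1)^m}{\gamma(s,\pi\times\tau,\psi)}\,W(1)=\frac{W(1)}{\gamma(s,\pi\times\tau,\psi^{-1})}.
\]
This completes the proof of Proposition \ref{prop:J}.

\section{Main theorem}\label{sec:main}
\subsection{The $\gamma$-factors of the lifting}
We recall that $\lambda$ is the constant for which
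\begin{equation}\label{eq:lambda}
\gamma(s,\Ind_{W_E}^{W_F}\theta',\psi)=\lambda\,\gamma(s,\theta',\psi\circ\tr_{E/F})
\end{equation}
holds for all characters $\theta'$ of $E^\times$.

\begin{thm}[Main theorem]\label{thm:main}
Let $E/F$ be cyclic of degree $m$, $\theta$ a unitary character of $E^\times$, and $K$ a compact open subgroup of $G_n$.
There is an $R_0$ such that, for every $R\geq R_0$, every irreducible generic representation $\tau$ of $G_n$, and every $K$-fixed $W\in\Wh(\tau,\psi^{-1})$, we have
\[
\lambda\,I_R(s,\theta,W)=\gamma(1-s,\pi_\theta^\vee\times\tau^\vee,\psi)\,W(1).
\]
Here $s$ lies in a right half-plane depending on $\tau$, in which the integral converges absolutely.
\end{thm}

\begin{proof}
By Proposition \ref{prop:IJ}, Corollary \ref{cor:HH}, Proposition \ref{prop:J} and \eqref{eq:gamma}, the assertion holds with $\lambda$ replaced by the constant $c$ of Corollary \ref{cor:HH}.
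This constant does not depend on $n$ or $\tau$.
We compute it by taking $n=1$, $\tau$ trivial and $W=1$.

In this case $X_E$ is the set of regular $z\in E^\times$, and $a_k$ is the $k$-th elementary symmetric function of the conjugates of $z$.
We have $Y=(a_1,\ldots,a_m)$, so $X_E(R)$ is defined by $|z|\leq R$.
Since $e_{i+1}A(Y)=e_i$, we have $\eta=\Delta(-A(Y))=1$.
Moreover $f=\tr_{E/F}z$ and $|dL|=|\disc z|^{1/2}dz$, where $dz$ is self-dual for $\psi\circ\tr_{E/F}$.
For large $R$, Tate's local functional equation gives
\[
I_R(s,\theta,1)=\int_{|z|\leq R}\theta(z)\,\psi(\tr_{E/F}z)\,|\Nm z|^{s-1}\,dz=\gamma(1-s,\theta^{-1},\psi\circ\tr_{E/F}).
\]
Comparing with \eqref{eq:lambda}, we get $c=\lambda$.
\end{proof}

The constant in Theorem \ref{thm:HH} was determined by Hiraga--Ichino \cite{HI} in the normalization of Kottwitz and Shelstad.
The last step above spares us a comparison of conventions.

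\begin{rem}\label{rem:product}
Let $E_1,\ldots,E_r$ be cyclic extensions of $F$, of degrees $m_i$.
The crystal for $m=\sum m_i$ is the product of the crystals for the $m_i$, compatibly with the action of $\prod\mathfrak{S}_{m_i}$.
Under this decomposition $f$ is additive, while $b$ and $\Omega$ are multiplicative.
Hence the twist by $\prod E_i$ is birationally the product of the twists by the $E_i$.
We can apply Theorem \ref{thm:main} to one factor after another, starting with the leftmost and letting $R\to\infty$ each time.
The iterated integral, with the factor $\prod\lambda_i\kappa_i(\eta_i)$, equals $\prod\gamma(1-s,\pi_{\theta_i}^\vee\times\tau^\vee,\psi)\,W(1)$.
This product is the $\gamma$-factor of the lifting from $\prod E_i^\times$.
\end{rem}

\subsection{Forms of the principal series}
In this subsection $m\geq2$ and $n=m-1$.
Let $\mathcal{S}$ be the space of smooth functions $\varphi$ on $G_n$ which satisfy $\varphi(ug)=\psi(u)^{-1}\varphi(g)$ for $u\in U_n$ and have compact support modulo $U_n$.
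Let $\mathcal{H}$ be its completion for the $L^2$-norm on $U_n\backslash G_n$.

\begin{thm}\label{thm:forms}
For $\varphi\in\mathcal{S}$ and $g\in G_n$, the integral
\[
(\mathcal{F}_\theta\varphi)(g)=\lambda\int_{X_E(R)}\kappa(\eta)\,\theta(z)\,|\Nm z|^{\frac12}\,\psi(f)\,\delta(b)^{-\frac12}\,\varphi(bg)\,|\Omega|
\]
converges absolutely and is independent of $R$ for large $R$.
The operator $\mathcal{F}_\theta$ extends to a bounded invertible operator on $\mathcal{H}$.
The formulas
\begin{align*}
\left(\sm{h&0\\0&1}\cdot\varphi\right)(g)&=\varphi(gh),\\
\left(\sm{I_n&x\\0&1}\cdot\varphi\right)(g)&=\psi(-e_ngx)\,\varphi(g),\\
\mathcal{F}_\theta\left(\sm{I_n&0\\y&1}\cdot\varphi\right)(g)&=\psi(y\,g^{-1}\,{}^te_1)\,(\mathcal{F}_\theta\varphi)(g)
\end{align*}
define an irreducible unitary representation of $G_m$ on $\mathcal{H}$, whose space of smooth vectors is isomorphic to $\pi_{\theta^{-1}}$.
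\end{thm}

\begin{proof}
Put $\sigma=\pi_{\theta^{-1}}=\pi_\theta^\vee$.
For $W\in\Wh(\sigma,\psi^{-1})$, put
\[
k_W(g)=W\begin{pmatrix}g&0\\0&1\end{pmatrix},\qquad k'_W(g)=W\begin{pmatrix}0&1\\-g&0\end{pmatrix}.
\]
The Kirillov model $\{k_W\}$ contains $\mathcal{S}$ (see \cite{BZ}), and the $L^2$-norm of $k_W$ is finite and $G_m$-invariant by \cite{Be}.
Applying these facts to $\sigma^\vee$ and $\widetilde{W}$, we see that they also hold for $k'_W$.
Thus $W\mapsto k_W$ identifies the unitary completion of $\sigma$ with $\mathcal{H}$, and $k_W\mapsto k'_W$ extends to a nonzero multiple of a unitary operator.

Matrix multiplication shows that the first two formulas describe the action on $k_W$, and that $\sm{I_n&0\\y&1}$ multiplies $k'_W(g)$ by $\psi(yg^{-1}\,{}^te_1)$.
The three types of elements generate $G_m$.
So it suffices to show that, if $\varphi=k_W\in\mathcal{S}$, then
\begin{equation}\label{eq:kernel}
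\lambda\,I_R(\tfrac12,\theta,\rho(g)\varphi)=\omega_\sigma(-1)^n\,k'_W(g)\quad\text{for large $R$.}
\end{equation}
By translation and linearity, we may assume that $g=1$, and that $\varphi$ is supported where $\val\circ\det$ equals a fixed integer $j$.
Then only the part of $X_E(R)$ where $\val(\Nm z)=j$ contributes.
On this part $B(Y)$ stays in a compact subset of $G_n$, so the integral converges absolutely by the integrability of $|D(A(Y))|^{-1/2}$ shown in Section \ref{sec:char}.

We use the Whittaker--Plancherel formula \cite{De}.
It provides a measure $\mu$ on the tempered dual of $G_n$ such that, for every $\phi\in\mathcal{S}$ and $g\in G_n$,
\[
\phi(g)=\int\phi_\tau(g)\,d\mu(\tau),\qquad \phi_\tau=\sum_{W'}\langle\phi,W'\rangle W',
\]
and the integral converges absolutely.
Here $\langle\phi,W'\rangle=\int_{U_n\backslash G_n}\phi\,\overline{W'}$, and $W'$ runs over an orthonormal basis of $\Wh(\tau,\psi^{-1})^K$, where $K$ is any compact open subgroup fixing $\phi$.

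For $\mathrm{Re}(s)$ large, expand
\[
\gamma(1-s,\sigma\times\tau^\vee,\psi)=\sum_i\gamma_i(\tau)\,q^{-i(s-\frac12)}.
\]
We apply Theorem \ref{thm:main} to $\varphi_\tau$, take the coefficient of $q^{-j(s-1/2)}$, and integrate over $\tau$.
This is legitimate because $R_0$ is independent of $\tau$, and because $B(Y)$ meets only finitely many cosets of $K$.
We get
\begin{equation}\label{eq:spectral}
\lambda\,I_R(\tfrac12,\theta,\varphi)=\int\gamma_j(\tau)\,\varphi_\tau(1)\,d\mu(\tau).
\end{equation}

On the other hand, we apply Theorem \ref{thm:JPSS} to $(\sigma,\tau^\vee,\psi^{-1})$ at $1-s$, and take $-w_n{}^tg^{-1}$ as the new variable in $\widetilde\Psi$.
With \eqref{eq:gamma}, this gives
\[
\bigl\langle k'_W|\det|^{\frac12-s},W'\bigr\rangle
=\omega_\sigma(-1)^n\,\gamma(1-s,\sigma\times\tau^\vee,\psi)\,q^{j(s-\frac12)}\,\langle\varphi,W'\rangle
\]
for $\mathrm{Re}(s)$ large.
Let $\phi$ be the product of $k'_W$ and the characteristic function of $\{|\det|=1\}$.
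In Iwasawa coordinates, with torus part $\diag(t_1,\ldots,t_n)$, the quantities $|t_1|^{-1}$ and $|t_i/t_{i+1}|$ are bounded on the support of $k'_W$.
Hence $\phi\in\mathcal{S}$.
Comparing constant terms in the last equality, we get $\phi_\tau=\omega_\sigma(-1)^n\gamma_j(\tau)\varphi_\tau$.
So the right-hand side of \eqref{eq:spectral} is $\omega_\sigma(-1)^n\phi(1)$, which proves \eqref{eq:kernel}.
\end{proof}

\subsection{Necessity of the factor $\kappa(\eta)$}
Let $I_R^\natural(s,\theta,W)$ be the integral $I_R(s,\theta,W)$ with the factor $\kappa(\eta)$ removed.
For $\mathrm{Re}(s)$ large, it is a convergent Laurent series in $q^{-s}$.

\begin{prop}\label{prop:nec}
Let $n=m\geq2$.
There are a unitary character $\theta$ of $E^\times$ and a supercuspidal representation $\tau$ of $G_m$ with the following properties.
\begin{enumerate}
\item The factor $\gamma(1-s,\pi_\theta^\vee\times\tau^\vee,\psi)$ is a monomial in $q^{-s}$.
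\item If $W\in\Wh(\tau,\psi^{-1})$ satisfies $W(1)=1$, then for every large $R$ the series $I_R^\natural(s,\theta,W)$ has infinitely many nonzero terms.
\end{enumerate}
\end{prop}

\begin{proof}
We first choose a supercuspidal $\tau$ with trivial central character and $\tau\otimes\kappa\not\cong\tau$.
Take a uniformizer $\varpi$ with $\kappa((-1)^{m-1}\varpi)\neq1$, and put $\Pi=\sm{0&I_{m-1}\\\varpi&0}$.
Let $I^+$ be the standard pro-$p$ Iwahori subgroup.
Let $\tau$ be a simple supercuspidal representation, compactly induced from a character of $F^\times I^+\langle\Pi\rangle$ which is trivial on $F^\times$ and affine generic on $I^+$.
If $\kappa$ is wildly ramified, twisting by $\kappa$ changes the depth $1/m$.
If $\kappa$ is tame, twisting does not change the inducing character on $F^\times I^+$, but changes its value at $\Pi$.
It then changes the isomorphism class, by the parametrization of simple supercuspidal representations (\cite{KL}; see also \cite[Section 2.3]{Oi}).

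Since $\pi_\theta\otimes\kappa\cong\pi_\theta$, no $\pi_\theta$ is an unramified twist of $\tau^\vee$.
The $L$-factors of the pair $(\pi_\theta,\tau)$ and of its dual are therefore trivial, and (1) holds for every $\theta$.

Let $\Theta_\tau$ be the ordinary character of $\tau$.
By the Jacquet--Langlands correspondence \cite{DKV}, on the regular elements of $E^\times$ it agrees up to sign with the character of a finite-dimensional smooth representation of the unit group of a division algebra.
So it is bounded there, and it is a nonzero constant near $1$.
Hence there is a character $\theta$ of the compact group $E^\times/F^\times$ such that
\begin{equation}\label{eq:nonzero}
\int_{E^\times/F^\times}|D(z)|^{\frac12}\,\Theta_\tau(z)\,\theta(z)\,dz\neq0.
\end{equation}

Put $\Theta^\natural(g)=|D(g)|^{-1/2}\sum_{z\sim g}\theta(z)$.
As in Proposition \ref{prop:IJ}, we have $I_R^\natural(s,\theta,W)=J_R(s,\Theta^\natural,W)$.
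The function $\Theta^\natural$ is invariant under conjugation and under the center, so the substitutions leading to \eqref{eq:scale} and \eqref{eq:large} apply to it.
We make these substitutions, which replace $\psi$ by $\psi_t$, and then average over conjugation by $Q_m$.
By \eqref{eq:M}, we find that $I_R^\natural(s,\theta,W)$ is a nonzero monomial times
\[
\int_{G_m\cap\Mat_m(\mcO)}\Theta^\natural(g)\,M_\tau(g)\,\psi_t(g_{m1})\,|\det g|^s\,dg.
\]

The matrix coefficient $M_\tau$ has compact support modulo the center.
For $j$ large, the part of its support where $\val(\det g)=j$ lies in $\Mat_m(\mfc)$.
For such $j$, the coefficient of $q^{-js}$ in the last integral is
\[
c_j=\int_{\val(\det g)=j}\Theta^\natural(g)M_\tau(g)\,dg.
\]
We have $c_{j+m}=c_j$, and the sum of $m$ consecutive $c_j$ is a positive multiple of $\int_{G_m/F^\times}\Theta^\natural M_\tau$.
Since $M_\tau(1)=1$, Harish-Chandra's formula for supercuspidal characters \cite{HC} gives
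\[
\int_{G_m/F^\times}M_\tau(xzx^{-1})\,dx=\deg(\tau)^{-1}\Theta_\tau(z)
\]
for regular $z\in E^\times$, where $\deg(\tau)$ is the formal degree.
By the Weyl integration formula, $\int_{G_m/F^\times}\Theta^\natural M_\tau$ is thus a positive multiple of \eqref{eq:nonzero}.
This proves (2).
\end{proof}

\end{document}
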